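# Excitation Spectrum of the Holstein Model above the Two-Phonon Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Holstein polaron on the infinite lattice $\mathbb Z^d$ at small coupling $g$. We construct an exact unitary transformation that turns the Hamiltonian into that of one free polaron and free phonons. For $d\ge2$ and any ratio of phonon frequency to hopping, it exists at all energies below $g^{-\kappa}$, outside windows of half-width $g^\kappa$ around the thresholds. For $d\ge3$ and a phonon frequency larger than the bandwidth, no window is needed. At these energies the polaron band is the only eigenvalue at fixed total momentum, and there is no singular continuous spectrum.

## I. Introduction

The Holstein model [1] couples a lattice electron to local oscillators of a single frequency. Robin [2] proposed to label all its eigenstates by one polaron and a set of renormalized phonons, and constructed the corresponding unitary transformation by second order perturbation theory. That expansion has no error control, and its denominators vanish when the electron can emit a real phonon. Numerical work later found additional polaron bands at stronger coupling [3], so the range of validity of this labelling needs a proof.

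The closest rigorous results concern continuum polarons. At weak coupling and for $d\ge3$, Minlos and then Angelescu, Minlos and Zagrebnov constructed the polaron branch and the one-boson branch [4]. Seiringer and Mitrouskas excluded excited eigenvalues below the continuum at weak coupling [5]. At any coupling, Møller and Rasmussen excluded singular continuous spectrum below the two-boson threshold [6]. Dybalski and Møller proved asymptotic completeness in the same range, and left higher energies as an open problem [7]. The completeness theorem of Fröhlich, Griesemer and Schlein [8] allows many bosons, but needs them to outrun the electron, which rules out dispersionless phonons. We know of no completeness theorem for a polaron above the two-phonon threshold.

Here we prove one for the Holstein model at weak coupling. It allows a number of phonons that grows like a power of $1/g$, and it includes cascades of real emissions.

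Let $\mathcal F$ be the phonon Fock space over $\ell^2(\mathbb Z^d)$, with vacuum $\Omega$ and number operator $N$. On $\mathcal H=\ell^2(\mathbb Z^d)\otimes\mathcal F$ the Hamiltonian is

$$H=T+\omega N-\lambda(a+a^\dagger),\qquad a=\sum_xP_xb_x,\qquad \lambda=g\omega. \tag{1}$$

Here $P_x=c_x^\dagger c_x$, the hopping $T$ has dispersion $\varepsilon(k)=-2t\sum_j\cos k_j$, and $t,\omega>0$. The operator $H$ is self-adjoint on the domain of $N$. Measuring phonon positions from the electron and taking the Fourier transform in the electron position gives the fibers

$$H(K)=\varepsilon(K-Q)+\omega N-\lambda(b_0+b_0^\dagger),$$

where $Q$ is the phonon momentum.

Let $E(k)=\inf\operatorname{spec}H(k)$. Let $\Psi(k)$ be the normalized ground state with positive overlap with $\Omega$; Section II constructs it for all the momenta we use. Write $V\varphi$ for the polaron wave packet with fibers $\varphi(k)\Psi(k)$. The free model and its identification with physical states are

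$$H^{\rm as}=E(k)+\omega N\quad\text{on}\quad L^2\big(\{k:E(k)<E(0)+\omega\}\big)\otimes\mathcal F,$$

$$\mathcal J\big(\varphi\otimes b^\dagger_{y_1}\cdots b^\dagger_{y_m}\Omega\big)=b^\dagger_{y_1}\cdots b^\dagger_{y_m}V\varphi .$$

Let $\mathcal C=\{-2dt+4jt:0\le j\le d\}$ be the set of critical values of $\varepsilon$. Define the thresholds by

$$\mathcal T=\begin{cases}\mathcal C+\omega\mathbb N_0,& d=1,2,\\ -2dt+\omega\mathbb N_0,& d\ge3,\ \omega\le4dt,\\ \emptyset,& d\ge3,\ \omega>4dt,\end{cases}$$

and the admissible energies by

$$\mathcal I=\{\mathcal E<g^{-\kappa}:\ \operatorname{dist}(\mathcal E,\mathcal T)>g^\kappa\}.$$

In the single case $d=1$, $\omega\le4t$, we also require $\mathcal E<-2t+2\omega$.

**Theorem.** *Fix $d,t,\omega$. There are $\kappa,g_0>0$ such that the following holds for $0<g<g_0$.*

*(i) The limits*

$$W_\pm=\operatorname*{s-lim}_{\tau\to\pm\infty}e^{i\tau H}\mathcal J e^{-i\tau H^{\rm as}}1_{\mathcal I}(H^{\rm as})$$

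*exist and are unitary from $\operatorname{Ran}1_{\mathcal I}(H^{\rm as})$ onto $\operatorname{Ran}1_{\mathcal I}(H)$. They commute with translations, and $HW_\pm=W_\pm H^{\rm as}$.*

*(ii) The same holds at every fixed total momentum $K$. In $\mathcal I$, the operator $H(K)$ has no singular continuous spectrum and no eigenvalue other than $E(K)$.*

The proof uses the continued fraction in the phonon number, familiar from approximate theories of this model [9]. It also uses Combes–Thomas weights [10], an extended space of spectator phonons [11], and Kato's smoothness theory [12]. Two observations make these tools work for many phonons. The distance from the electron to the $n$-th farthest phonon commutes with the interaction. Also, for $d\ge2$, the damping of a fast electron dominates its exchange with distant phonons.

We first treat the polaron alone, and then add the phonons.

## II. The single polaron

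Put $\delta=g^\kappa$ and $e_1=\omega-2dt$, the bare emission threshold. We write $A\lesssim B$, or $B\gtrsim A$, for $A\le C\delta^{-C}B$. The constant $C$ depends only on $d,t,\omega$ and on the order of any derivative being estimated.

Since $\lambda=\omega\delta^{1/\kappa}$, a quantity $\lesssim\lambda^\theta$ with fixed $\theta>0$ is smaller than any prescribed power of $\delta$ once $\kappa$ and $g_0$ are small. We use this finitely many times, with exponents independent of $\kappa$. Momentum integrals are normalized, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

It suffices to work on an interval $I=(\mathcal E_*-\delta/64,\mathcal E_*+\delta/64)$ with $\mathcal E_*\in\mathcal I$. Define

$$n=\begin{cases}\lfloor(\mathcal E_*+2dt)/\omega\rfloor,&\omega\le4dt,\\ \text{an integer nearest to }\mathcal E_*/\omega,&\omega>4dt,\end{cases} \tag{2}$$

with negative values replaced by $0$. Then $n\lesssim1$. Every $e\in I-n\omega$ satisfies

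$$e\le e_1-\tfrac78\delta,\qquad\text{and, if }n\ge1,\quad e\ge\begin{cases}-2dt+\frac78\delta,&\omega\le4dt,\\ -\omega/2-\delta,&\omega>4dt.\end{cases} \tag{3}$$

We call the $m$-phonon subspace $\mathcal H_m$ *level $m$*, and denote its projection by $\Pi_m$. Let $H_{\ge m}$ be the compression of $H$ to the levels $\ge m$. Set $\bar R_m(z)=(H_{\ge m}-z)^{-1}$, extended by zero to the lower levels. Finally let $s=2\sqrt{n+1}$ and $\alpha=c\delta$, with $c$ a small constant.

**Lemma 1.** *Let $f$ be a function of the positions that changes by at most $2$ when the electron hops, and does not change when a phonon is added on the electron's site. Let $m\in\{0,n\}$ and $\operatorname{Re}\zeta\le e_1-\delta/8$. Then, for $U=e^{\alpha f}$ and for $U=s^Ne^{\alpha f}$,*

$$\|U\bar R_{m+1}(m\omega+\zeta)U^{-1}\|\lesssim1 .$$

*Proof.* On level $m+j$ with $j\ge1$, the free operator is $T+j\omega-\zeta$. Its real part is at least $\delta/8+(j-1)\omega$. Conjugation by $e^{\alpha f}$ changes $T$ by at most $2dt(e^{2\alpha}-1)\le\delta/16$ in norm. The conjugated free resolvent therefore has norm at most $C/(j\delta)$.

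The interaction commutes with $f$. Conjugation by $s^N$ turns it into $-\lambda(s^{-1}a+sa^\dagger)$, whose norm on level $m+j$ is $\lesssim\lambda j$. Its product with the conjugated free resolvent has norm $\lesssim\lambda$, so the Neumann series converges. ∎

Let $r$ be the distance from the electron to the farthest phonon, with $r=0$ in the vacuum. In the fiber $k$ put

$$\Phi(k,\zeta)=\bar R_1(\zeta)b_0^\dagger\Omega,\qquad\sigma(k,\zeta)=\langle b_0^\dagger\Omega,\Phi(k,\zeta)\rangle .$$

Lemma 1 with $m=0$ and $f=r+|x|$ shows that the Fourier coefficients of $s^Ne^{\alpha r}\Phi$ decay at rate $\alpha$. Hence, for $\operatorname{Re}\zeta\le e_1-\delta/6$, this vector and $\sigma$ are smooth in $k$ and analytic in $\zeta$, with each derivative $\lesssim1$.

By the Schur complement formula, the spectrum of $H(k)$ below $e_1-\delta/8$ consists of the zeros of

$$F(k,\zeta)=\varepsilon(k)-\zeta-\lambda^2\sigma(k,\zeta).$$

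This function is strictly decreasing for real $\zeta$. If $\varepsilon(k)<e_1-\delta/4$, it has exactly one zero, which is the simple eigenvalue $E(k)$. By the implicit function theorem, $E-\varepsilon$ and its derivatives are $\lesssim\lambda^2$. The eigenvector is proportional to $\Omega+\lambda\Phi(k,E(k))$, so

$$s^Ne^{\alpha r}\Psi(k)\ \text{ is smooth in }k,\qquad\|s^N(\Psi(k)-\Omega)\|\lesssim\lambda. \tag{4}$$

For the other momenta, $H(k)$ has no spectrum below $e_1-\delta/3$.

Choose a smooth real function $\tilde e$ on the torus that equals $E$ on $\{\varepsilon\le e_1-\delta/2\}$, with $\tilde e-\varepsilon$ and its derivatives $\lesssim\lambda^2$. Choose also a smooth $0\le\chi\le1$, supported in that set and equal to $1$ on $\{\varepsilon\le e_1-5\delta/8\}$.

By (3), a state of $H^{\rm as}$ with energy in $I$ has exactly $n$ phonons. More phonons would require $E(k)\le-2dt-7\delta/8$. Fewer would require $E(k)>E(0)+\omega$ if $\omega\le4dt$, or $E(k)>2dt+\delta$ if $\omega>4dt$. Thus on $I$ we may replace $H^{\rm as}$ by

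$$H'=\tilde e(k)+n\omega\quad\text{on }\mathcal H_n,$$

and $\chi=1$ on $\operatorname{Ran}1_I(H')$. For $n=0$ we have now proved the theorem on $I$, with $W_\pm=V$. From here on $n\ge1$.

For bounded $\zeta$ with $\operatorname{Re}\zeta\le e_1-3\delta/4$, and for each fixed $l$, we can write

$$\frac1{F(k,\zeta)}=\frac{u(k,\zeta)}{\tilde e(k)-\zeta},\qquad\|u-1\|_{C^l}\lesssim\lambda^2. \tag{5}$$

Indeed, where $\tilde e=E$ we have $F=(E-\zeta)(1+\lambda^2q)$, with $q$ the divided difference of $\sigma$ between $\zeta$ and $E$. Where $\varepsilon>e_1-5\delta/8$ we have $|\varepsilon-\zeta|\ge\delta/8$, and the bound is immediate.

The next lemma describes the kernel of such a propagator. It applies both to $\tilde e$ and to $\varepsilon$ itself.

**Lemma 2.** *There are $l\in\mathbb N$ and $0<\beta\le\frac12$, depending only on $d$, with the following property. Let $\tilde e$ be real with $\|\tilde e-\varepsilon\|_{C^l}\lesssim\lambda^2$. Let $\zeta$ lie in a fixed bounded set, with $\operatorname{Im}\zeta>0$. If $d\le2$, assume $\operatorname{dist}(\operatorname{Re}\zeta,\mathcal C)\ge\delta/2$. Then*

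$$G(x)=\int\frac{e^{ik\cdot x}u(k)}{\tilde e(k)-\zeta}\,dk\quad\text{satisfies}\quad|G(x)|\lesssim\|u\|_{C^l}\langle x\rangle^{-\beta},$$

*where the last factor is omitted for $d=1$. If moreover $\|u-1\|_{C^l}\lesssim\lambda^2$ and $|\operatorname{Re}\zeta|\le2dt-\delta/2$, then $\operatorname{Im}G(0)\gtrsim1$.*

*Proof.* For the upper bound normalize $\|u\|_{C^l}=1$ and split $u$ with a smooth partition of unity.

On a piece where $\nabla\tilde e\ne0$, take $\tilde e$ as a coordinate. The piece becomes $\int h(e,x)(e-\zeta)^{-1}de$, where $h$ is an oscillatory integral over the level set $\tilde e=e$, and $|\partial_eh|\lesssim\langle x\rangle$. Suppose that $|h|\lesssim\langle x\rangle^{-\beta'}$ with $\beta'\le1$. Subtracting $h(\operatorname{Re}\zeta,x)$ on $|e-\operatorname{Re}\zeta|<\langle x\rangle^{-2}$ bounds the piece by $\langle x\rangle^{-\beta'}\log(2+|x|)$.

We obtain the decay of $h$ from van der Corput's lemma [13]. If a derivative of order $j\ge1$ of a phase $\phi$ is bounded away from zero, then $\int e^{iR\phi}\psi=O(R^{-1/j})$. The constant is controlled by that lower bound, the $C^{j+1}$ norm of $\phi$ and the $C^1$ norm of $\psi$.

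*The case $d\ge3$.* No open piece of a regular level surface of $\varepsilon$ lies in a hyperplane. Otherwise, by analyticity, $\varepsilon$ would be constant on the whole hyperplane in $\mathbb R^d$. The Hessian $2t\operatorname{diag}(\cos k_j)$ would vanish on its tangent space, so it would have rank at most two. Some $\cos k_j$ would then vanish identically on the hyperplane. The hyperplane would be $k_j=\text{const}$, on which $\varepsilon$ is not constant.

So at each regular point, and for each unit vector $\xi$, some derivative of $\xi\cdot k$ along the level surface is nonzero. Outside fixed small balls around the critical points, compactness makes the order and the lower bound uniform. They persist for $\tilde e$, and this gives the decay of $h$.

On the balls the Hessian is nondegenerate. Write $(\tilde e-\zeta)^{-1}=i\int_0^\infty e^{-i\tau(\tilde e-\zeta)}d\tau$. The $k$ integral is $O(\langle\tau\rangle^{-d/2})$ uniformly in $x$, by stationary phase. For $\tau\le c|x|$ it is also $O(\langle x\rangle^{-2})$, by two integrations by parts. These pieces are therefore $O(\langle x\rangle^{-1/2})$.

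*The case $d\le2$.* The part with $|\varepsilon-\operatorname{Re}\zeta|\ge\delta/8$ is smooth and contributes $\lesssim\langle x\rangle^{-1}$. Where $|\varepsilon-\operatorname{Re}\zeta|\le\delta/4$, we have $|\nabla\varepsilon|^2\ge c\delta$.

For $d=2$, the curvature of a level curve has the numerator

$$8t^3(\cos k_1+\cos k_2)(1-\cos k_1\cos k_2).$$

Its modulus is $\gtrsim1$ in this region, so the same is true for the level curves of $\tilde e$. Cut each curve into $\lesssim1$ arcs, on each of which the first or second derivative of $k\cdot x$ has modulus $\gtrsim|x|$. This gives $|h|\lesssim\langle x\rangle^{-1/2}$.

For $d=1$, consider a neighbourhood of a solution $k_0$ of $\tilde e(k_0)=\operatorname{Re}\zeta$. Replace $u/(\tilde e-\zeta)$ there by $u(k_0)/[\tilde e'(k_0)(k-k_0)-i\operatorname{Im}\zeta]$. The error is pointwise $\lesssim1$. The Fourier integral of the replacement over a symmetric interval is $\lesssim1$, because the Dirichlet integral is bounded.

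*The lower bound.* By the upper bound applied to $u-1$, we may take $u=1$. Write $k=(k_1,k')$, and pick $k'_0$ with $-2t\sum_{j\ge2}\cos k_{0,j}'=(1-1/d)\operatorname{Re}\zeta$. For $|k'-k_0'|\le c\delta$, the function $k_1\mapsto\tilde e(k_1,k')$ has bounded derivative and covers an interval of length $c\delta$ centred at $\operatorname{Re}\zeta$. Integrating $\operatorname{Im}(\tilde e-\zeta)^{-1}$ over this set gives $\operatorname{Im}G(0)\ge c'\delta^d$. ∎

We will let such a propagator $G$ act on the electron while the phonon positions $Y$ stay fixed. For any multiplication operator $v(x;Y)$, the Hilbert–Schmidt norm at fixed $Y$ gives

$$\|vGv\|\le\sup_x|G(x)|\ \sup_Y\sum_x|v(x;Y)|^2. \tag{6}$$

## III. General Case

Order the distances from the electron to the phonons decreasingly, and complete the list with zeros. Let $D$ be its $n$-th entry, and put $w=e^{-\alpha D}$.

A hop changes $D$ by at most $1$. Adding a phonon on the electron's site does not change the list. So $D$ commutes with $a$ and $a^\dagger$, and Lemma 1 applies with $f=\pm D$. On the levels below $n$ we have $w=1$. On level $n$, $D$ is the distance to the nearest phonon.

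Our first goal, reached in subsection C, is the estimate

$$\sup_{\operatorname{Re}z\in I,\ 0<\operatorname{Im}z\le1}\|w(H-z)^{-1}w\|<\infty. \tag{7}$$

Fix such a $z$, and set $\zeta=z-n\omega$ and $R_m=\Pi_m\bar R_m(z)\Pi_m$. The Schur complement formula gives

$$R_m=\big(T+m\omega-z-\lambda^2aR_{m+1}a^\dagger\big)^{-1}\quad\text{on }\mathcal H_m, \tag{8}$$

$$\bar R_m=\bar R_{m+1}+(1+\lambda\bar R_{m+1}a^\dagger)R_m(1+\lambda a\bar R_{m+1}). \tag{9}$$

### A. Spectator phonons

Let $\mathcal F_n$ be the $n$-phonon space. We regard the second factor of $\mathcal H\otimes\mathcal F_n$ as $n$ uncoupled spectators. On this space $H,N,a$ and $r$ refer to the first factor. Let $\rho$ be the distance from the electron to the nearest spectator. Define

$$J_n\big(\psi\otimes b^\dagger_{y_1}\cdots b^\dagger_{y_n}\Omega\big)=b^\dagger_{y_1}\cdots b^\dagger_{y_n}\psi,\qquad X=\sum_yP_yJ_{n-1}(1\otimes b_y),$$

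and write $J=J_n$.

On $\mathcal H_j\otimes\mathcal F_n$, the map $J$ is symmetrization multiplied by $\binom{n+j}{j}^{1/2}\le(n+1)^{j/2}$. So $\|Js^{-N}\|\le1$, and $Js^{-N}$ maps into the domain of $N$. For $j=0$ it identifies $\mathcal H_0\otimes\mathcal F_n$ with $\mathcal H_n$, and there $\rho=D$. The canonical commutation relations give

$$a^\dagger J=Ja^\dagger,\qquad aJ=Ja+X,\qquad HJ=J(H+n\omega)-\lambda X. \tag{10}$$

The operator $X$ absorbs a spectator on the electron's site, and it satisfies

$$X=Xe^{-\alpha\rho},\qquad\|e^{\alpha D}Xe^{-\alpha r}s^{-N}\|\le\sqrt n. \tag{11}$$

To see the bound, note that the $P_y$ are mutually orthogonal, so $\|Xs^{-N}\|\le\sqrt n$. After the absorption only $n-1$ spectators remain. At most $n-1$ phonons are then farther than $r$, so $D\le r$. Since $X$ has nonnegative matrix elements in the position basis, the weights cannot increase its norm.

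### B. The level with $n$ phonons

Compressing the last identity of (10) gives

$$\bar R_{n+1}(z)J=J\bar R_1(\zeta)+\lambda\bar R_{n+1}(z)X\bar R_1(\zeta).$$

Together with the other two identities, this yields on $\mathcal H_n$

$$aR_{n+1}a^\dagger=\sigma(k,\zeta)+\Pi_n\big(1+\lambda a\bar R_{n+1}(z)\big)X\bar R_1(\zeta)a^\dagger, \tag{12}$$

where $k$ is the electron momentum.

Multiply the last term on both sides by $e^{\alpha D}$. The left weight passes through $\Pi_n(1+\lambda a\bar R_{n+1})$ by Lemma 1. What remains is

$$e^{\alpha D}X\bar R_1a^\dagger e^{\alpha\rho}=\big[e^{\alpha D}Xe^{-\alpha r}s^{-N}\big]\big[s^Ne^{\alpha(r-\rho)}\bar R_1a^\dagger e^{\alpha\rho}\big].$$

The first bracket is bounded by (11). The second acts on states with $N=r=0$. It is $\lesssim1$ by Lemma 1 with $f=r-\rho$, applied at fixed spectator positions. Hence

$$aR_{n+1}a^\dagger=\sigma(k,\zeta)+w\Delta w,\qquad\|\Delta\|\lesssim1 .$$

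Let $G_n=1/F(k,\zeta)$. On level $n$ we have $\sum_xw^2\le Cn\alpha^{-d}$. So (5), (6) and Lemma 2 give $\|wG_nw\|\lesssim1$. By (8), $R_n=G_n+\lambda^2G_nw\Delta wR_n$, and therefore

$$\|wR_nw\|\lesssim1,\qquad\|w(R_n-G_n)w\|\lesssim\lambda^2. \tag{13}$$

### C. The levels with fewer phonons

Call a level $m<n$ *open* if $\omega\le4dt$ and $\operatorname{Re}z-m\omega\le2dt+\omega/2$. Otherwise call it *closed*. The open levels lie directly below $n$, and there are at most $1+4dt/\omega$ of them. On these levels the electron can emit a real phonon.

Define scalar damping terms and propagators recursively, going down through the open levels:

$$\gamma_m=G_{m+1}(0),\qquad G_m=(T+m\omega-z-\lambda^2\gamma_m)^{-1}.$$

For an open level $m$, (3) gives

$$-2dt+\tfrac78\delta\le\operatorname{Re}z-(m+1)\omega\le2dt-\omega/2 .$$

For $d\le2$, the numbers $\operatorname{Re}z-m\omega$ with $0\le m\le n$ stay at distance at least $7\delta/8$ from $\mathcal C$. So Lemma 2 applies at each step. It gives $|\gamma_m|\lesssim1$, $\operatorname{Im}\gamma_m\gtrsim1$, and the kernel bound for $G_m$.

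Let $p_L$ project on the configurations with a phonon within distance $L$ of the electron. By (6), $\|p_LG_mp_L\|\lesssim\langle L\rangle^d$. The operator $G_m$ is normal, and

$$\operatorname{Im}G_m=(\operatorname{Im}z+\lambda^2\operatorname{Im}\gamma_m)\,G_m^\dagger G_m .$$

Consequently

$$\|G_m\|\lesssim\lambda^{-2},\qquad\|G_mp_L\|=\|p_LG_m\|\lesssim\lambda^{-1}\langle L\rangle^{d/2}. \tag{14}$$

Put $\theta=\beta/d$. We prove by downward induction that on every open level

$$\|R_m\|\lesssim\lambda^{-2},\qquad\eta_m:=\|p_0(R_m-G_m)p_0\|\lesssim\lambda^\theta. \tag{15}$$

The induction starts from $\eta_n\lesssim\lambda^2$, which follows from (13).

On symmetric wave functions $\psi(x;y_1,\dots,y_m)$, direct computation gives

$$aG_{m+1}a^\dagger=\gamma_m+\sum_{j=1}^mG_{m+1}(x-y_j)\,S_j, \tag{16}$$

where $S_j$ exchanges $x$ and $y_j$. The first term reabsorbs the phonon just emitted. The others absorb a phonon that was already present.

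Take $L=\lambda^{-1/d}$ and split each exchange term at $|x-y_j|=L$, a distance that $S_j$ preserves. Since $a=ap_0$, we obtain

$$U_m:=aR_{m+1}a^\dagger-\gamma_m=A_m+p_LB_mp_L,$$

$$\|B_m\|\lesssim1,\qquad\|A_m\|\lesssim L^{-\beta}+\eta_{m+1}\lesssim\lambda^\theta .$$

This is the only place where the decay of the kernel is used. For $d=1$, our restriction on the energy leaves only $m=0$ as a possible open level, and the sum in (16) is then empty.

By (14),

$$\|\lambda^2G_mU_m\|\lesssim\|A_m\|+\lambda L^{d/2}\lesssim\lambda^\theta .$$

This norm is therefore at most $\frac12$. Then $R_m=(1-\lambda^2G_mU_m)^{-1}G_m$ gives $\|R_m\|\lesssim\lambda^{-2}$ and $\|R_mp_0\|\lesssim\lambda^{-1}$. Finally $R_m-G_m=\lambda^2G_mU_mR_m$, so

$$\eta_m\le\lambda^2\|p_0G_mU_m\|\,\|R_mp_0\|\lesssim\lambda\big(\lambda^{-1}\|A_m\|+L^{d/2}\big)\lesssim\lambda^\theta .$$

This proves (15). The number of induction steps is bounded independently of $g$, so the implicit constants remain of the form $C\delta^{-C}$.

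On a closed level, $\|(T+m\omega-z)^{-1}\|\le1/\delta$. For the highest closed level, (13) or (15) gives

$$\|aR_{m+1}a^\dagger\|\le n\|p_0R_{m+1}p_0\|\lesssim1,$$

so $\|R_m\|\le2/\delta$ by (8). On each lower level we then have $\|aR_{m+1}a^\dagger\|\le2n/\delta$, and the same bound $\|R_m\|\le2/\delta$ follows.

We can now prove (7). Apply (9) with $m=n$. By Lemma 1 with $f=\pm D$, the weights pass through the outer factors, so (13) bounds $w\bar R_nw$. For $m<n$, the operator $R_m$ is bounded uniformly in $z$. Moreover $a^\dagger R_m=wa^\dagger R_m$ and $R_ma=R_maw$, because $D$ commutes with $a$ and vanishes on level $m$. So (9) bounds $w\bar R_mw$ in terms of $w\bar R_{m+1}w$. After $n$ steps we reach $\bar R_0=(H-z)^{-1}$, which proves (7).

### D. The unitary transformation

We use the following form of the Kato–Lavine theorem [12]. Let $H,H'$ be self-adjoint, and let $\mathcal J'$ be bounded, with

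$$H\mathcal J'-\mathcal J'H'=AMA'.$$

Here $M$ is bounded, and $A,A'$ are bounded, self-adjoint and injective. Suppose that $A(H-z)^{-1}A$ and $A'(H'-z)^{-1}A'$ are uniformly bounded for $\operatorname{Re}z\in I$ and $0<\operatorname{Im}z\le1$. Then:

- Both operators have purely absolutely continuous spectrum in $I$.
- $\|Ae^{-i\tau H}\psi\|$ is square integrable in $\tau$ for $\psi\in\operatorname{Ran}1_I(H)$, and likewise for $A'$ and $H'$.
- The strong limits of $e^{i\tau H}\mathcal J'e^{-i\tau H'}1_I(H')$ and $e^{i\tau H'}\mathcal J'^\dagger e^{-i\tau H}1_I(H)$ exist. They are adjoint to each other and intertwine the two operators.

The square integrable functions here are uniformly continuous, so they tend to zero as $\tau\to\pm\infty$.

*Existence.* Take $\mathcal J'=J(V\chi\otimes1)$ on $\mathcal H_n$. It agrees with $\mathcal J$ on $\operatorname{Ran}1_I(H')$. By (4) it is bounded, and

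$$\|\mathcal J'-\chi\|\lesssim\lambda. \tag{17}$$

The operator

$$\Lambda=s^Ne^{\alpha(r-\rho)}(V\chi\otimes1)\langle\rho\rangle^d$$

is also bounded. Indeed, by (4), $s^Ne^{\alpha r}V\chi$ is a convolution in the electron position with an $\mathcal F$-valued kernel that decays faster than any power. Moving the electron by $v$ changes $\rho$ by at most $|v|$, and $e^{-\alpha\rho}\langle\rho+|v|\rangle^d\le C_\alpha\langle v\rangle^d$.

Now (10) and (11) give

$$H\mathcal J'-\mathcal J'H'=-\lambda X(V\chi\otimes1)=-\lambda\,w\,\big[e^{\alpha D}Xe^{-\alpha r}s^{-N}\big]\,\Lambda\,\langle\rho\rangle^{-d}.$$

The resolvent bound for $A=w$ is (7). The bound for $A'=\langle\rho\rangle^{-d}$ follows from (6) and Lemma 2. So $W_\pm$ exist on $I$.

*Isometry.* Let $\varphi\in\operatorname{Ran}1_I(H')$, and put $\varphi_\tau=e^{-i\tau H'}\varphi$ and $\Xi_\tau=(V\chi\otimes1)\varphi_\tau$. Then $\|\Xi_\tau\|=\|\varphi\|$, and

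$$\|s^N1_{\rho\le r}\,\Xi_\tau\|\le\|\Lambda\|\,\|\langle\rho\rangle^{-d}\varphi_\tau\|\longrightarrow0 .$$

On configurations with $\rho>r$, the spectators occupy sites disjoint from the other phonons. They can also be recovered from the merged configuration, as its $n$ farthest phonons. So $J$ maps distinct occupation number basis vectors with $\rho>r$ to distinct normalized basis vectors. It is isometric there, and $\|\mathcal J'\varphi_\tau\|\to\|\varphi\|$.

*Completeness.* Let $\psi\in\operatorname{Ran}1_I(H)$ have norm one, and put $\psi_\tau=e^{-i\tau H}\psi$. Since $H\ge\omega N/2-C$, we have $\|(a+a^\dagger)\psi_\tau\|\lesssim1$. Hence

$$\|(T+\omega N-\mathcal E_*)\psi_\tau\|\le\delta/32 .$$

Let $\Theta$ project on $|T+\omega N-\mathcal E_*|\le\delta/4$. Then $\|(1-\Theta)\psi_\tau\|\le\frac18$. By (3), $\Theta$ vanishes on the levels above $n$, and $\chi\Theta=\Theta$ on level $n$.

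The components of $\psi_\tau$ below level $n$ tend to zero, because $w=1$ there and $w\psi_\tau\to0$. Thus $\liminf\|\chi\Pi_n\psi_\tau\|\ge\frac78$. With (17),

$$\|W_\pm^\dagger\psi\|=\lim_{\tau\to\pm\infty}\|\mathcal J'^\dagger\psi_\tau\|\ge\tfrac34 .$$

So $W_\pm^\dagger$ is injective on $\operatorname{Ran}1_I(H)$, and the isometry $W_\pm$ is onto.

Countably many intervals $I$ cover $\mathcal I$. On each of them $W_\pm$ is given by the same limit, and by intertwining, disjoint energy sets have orthogonal images. Only finitely many $n$ occur, so $\mathcal J1_{\mathcal I}(H^{\rm as})$ is bounded and the limit exists on the whole spectral subspace. Translation invariance is inherited from $H$, $H^{\rm as}$ and $\mathcal J$. This proves (i).

*Fixed total momentum.* Every operator in (7) and in this subsection commutes with translations. In coordinates centred on the electron, $J$, $X$ and the weights do not depend on $K$. The fibers of the resolvents at nonreal $z$, and those of $\mathcal J'$ and $\Lambda$, are norm continuous in $K$. Each of our operator bounds therefore holds for every $K$, and the preceding argument applies in each fiber.

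In particular, $H(K)$ is purely absolutely continuous in $I$ when $n\ge1$. When $n=0$, its only possible spectrum in $I$ is $E(K)$. This proves (ii). ∎

## IV. Conclusion

On the spectral subspace of $\mathcal I$ we have the exact identity

$$W_\pm^\dagger HW_\pm=E(k)+\omega N .$$

The states there are labelled by a polaron of momentum $k$ and phonons of momenta $q_1,\dots,q_n$. Their total momentum is $k+\sum_iq_i$, and their energy is $E(k)+n\omega$. The collisions are described by the unitary operator $W_+^\dagger W_-$. The first term of the Neumann series for $\sigma$ gives back the second order dispersion used in [2].

When $\omega\le4dt$, the labelling differs from the perturbative one. Momenta above the emission threshold do not appear as labels at these energies. A fast electron ends as a slow polaron, and the number of phonons it leaves behind is fixed by the total energy through (2).

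We have not treated the threshold windows. For large $g^{-\kappa}$ they occupy a fraction $O(g^\kappa)$ of the energy range, and they are absent when $d\ge3$ and $\omega>4dt$. We have also not optimized $\kappa$. In one dimension the theorem covers many phonons only when $\omega>4t$. For smaller frequencies the exchange term in (16) does not decay, and the problem above the two-phonon threshold remains open.
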